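\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\les}{\lesssim}
\newcommand{\R}{{\mathbb R}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\veb}{\bar\varepsilon}
\newcommand{\Boxr}{\widetilde{\square}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{{\cal A}}\newcommand{\cC}{{\cal C}}\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}\newcommand{\cF}{{\cal F}}\newcommand{\cG}{{\cal G}}
\newcommand{\cK}{{\cal K}}\newcommand{\cM}{{\cal M}}\newcommand{\cP}{{\cal P}}
\newcommand{\cR}{{\cal R}}\newcommand{\cS}{{\cal S}}\newcommand{\cW}{{\cal W}}
\newcommand{\bF}{{\bf F}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Global stability of Minkowski space-time in harmonic gauge\\ for data without decay}
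\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper is concerned with perturbations of Minkowski space-time which are small but need not decay at space-like infinity. We work with the Einstein-scalar field equations
\begin{equation}\label{eq:E}
R_{\mu\nu}=\pa_\mu\psi\,\pa_\nu\psi,\qquad \square_g\psi=0
\end{equation}
for a Lorentzian metric $g$ and a real function $\psi$. The vacuum equations are the case $\psi\equiv0$. Minkowski space-time is the solution $g=m=-dt^2+\sum(dx^i)^2$, $\psi=0$ on $\R^{3+1}$.

An initial data set on $\R^3$ consists of a Riemannian metric $g_0$, a symmetric 2-tensor $k_0$ and two functions $\psi_0,\psi_1$, subject to the constraints
\begin{equation}\label{eq:constraints}
R(g_0)-|k_0|^2+(\tr k_0)^2=|d\psi_0|^2+\psi_1^2,\qquad
d\tr k_0-\operatorname{div}k_0=\psi_1\,d\psi_0 .
\end{equation}
By the theorems of Choquet-Bruhat \cite{CB} and Choquet-Bruhat--Geroch \cite{CB-G}, smooth data have a unique maximal globally hyperbolic development. The local construction uses {\it wave coordinates}, also called the harmonic gauge. These are defined by $\square_gx^\mu=0$, or equivalently
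\begin{equation}\label{eq:wave}
g^{\alpha\beta}\pa_\alpha g_{\beta\mu}=\tfrac12g^{\alpha\beta}\pa_\mu g_{\alpha\beta},
\end{equation}
and they turn \eqref{eq:E} into a system of quasilinear wave equations.

Equations \eqref{eq:E} and \eqref{eq:wave} are invariant under dilation of the coordinates. The corresponding size of the data at the scale $R\ge1$ is
\begin{equation}\label{eq:ER}
E(R)=\sum_{j\le15}R^{j-\frac32}\|\pa_x^j({g_0}_{ab}-\delta_{ab})\|_{L^2(A_R)}
+\sum_{j\le14}R^{j-\frac12}\|\pa_x^j(k_0,\pa_x\psi_0,\psi_1)\|_{L^2(A_R)},
\end{equation}
where $A_R=\{R\le1+r\le2R\}$ and $r=|x|$. A metric which approaches the Euclidean one at the rate $r^{-a}$ corresponds to $E(R)\sim R^{-a}$.

\medskip
\noindent{\bf Stability of Minkowski space-time without decay:}
{\it Decide whether the smallness of $\sup_RE(R)$ alone forces the development to be causally geodesically complete and to stay close to Minkowski space-time.}
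\medskip

We recall what is known, leaving aside for the moment the number of derivatives. Christodoulou and Klainerman \cite{C-K} proved global stability in vacuum for data which are Schwarzschildean up to an error $o(r^{-3/2})$. Lindblad and Rodnianski \cite{L-R2} proved it for \eqref{eq:E} in wave coordinates, with an error $o(r^{-1-a})$, $a>0$, using the weak null condition which they had found in \cite{L-R1}. Their theorem is the one we improve. Further proofs in wave gauges are due to Hintz--Vasy \cite{H-V} and Keir \cite{Ke}. For the Einstein--Klein--Gordon system, Ionescu--Pausader \cite{I-P} and LeFloch--Ma \cite{L-M} allowed decay slower than $r^{-1}$, though faster than $r^{-1/2}$.

Slower rates have been reached in vacuum in geometric gauges. Bieri \cite{Bi} treated the rate $r^{-1/2}$. Shen \cite{S1} treated $r^{-a}$ for every $a>0$, and Luk--Oh--Warnick \cite{L-O-W} gave another proof in this range. The weakest decay so far is in the recent paper of Shen \cite{S3}, which covers maximal vacuum data under a borderline condition that includes the smallness of $\sum_jE(2^j)^2$. In spherical symmetry, complete scalar field solutions with non-decaying characteristic data were obtained by Luk--Oh--Yang \cite{L-O-Y} and Shen--Wan \cite{S-W}.

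When only $\sup_RE(R)$ is small, Shen \cite{S2} proved stability of the vacuum equations in the exterior of an outgoing cone. The interior region is stated as an open problem in \cite{S3}. Chen and Klainerman \cite{Ch-K} constructed vacuum data on exterior ends which have this size and do not decay, and they conjectured that such data are unstable. We prove global stability under this hypothesis.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there are constants $\ve_0,C>0$ with the following property. Let $(g_0,k_0,\psi_0,\psi_1)$ be a smooth solution of \eqref{eq:constraints} on $\R^3$ such that
\begin{equation}\label{eq:small}
\ve:=\sup_{R\ge1}E(R)\le\ve_0 .
\end{equation}
Then the maximal globally hyperbolic development is future and past causally geodesically complete, and it is covered by one system of wave coordinates $(t,x)\in\R^{3+1}$. Set
$$
\veb(t)=\sup_{R\ge1}\ \min\big(1,(R/t)^{1/4}\big)E(R)\le\ve,\qquad t\ge1 .
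$$
The outgoing null hypersurface issuing from the sphere $\{t=1,\ r=1\}$ is a smooth graph $r=te^{\sigma}$, where $\sigma$ depends on $t\ge1$ and $x/r$ and $|\sigma|\le C\veb(t)$. For $t\ge1$,
\begin{align}
|g-m|&\le C\,\veb(t+r),\label{eq:main1}\\
|\pa g|+|\pa\psi|&\le C\ve\,(t+r)^{-1+\delta}\big(1+|r-te^\sigma|\big)^{-\delta}.\label{eq:main2}
\end{align}
\end{theorem}

No symmetry, maximality or finiteness of the mass is assumed, and $\psi_0$ may grow logarithmically. Condition \eqref{eq:small} holds if
$$
\sum_{j\le15}(1+r)^j|\pa_x^j({g_0}_{ab}-\delta_{ab})|+\sum_{j\le14}(1+r)^{j+1}|\pa_x^j(k_0,\pa_x\psi_0,\psi_1)|
$$
is uniformly small. Thus, at this level of differentiability, the instability conjectured in \cite{Ch-K} occurs neither as incompleteness nor as departure from a neighborhood of $m$. The Christoffel symbols always tend to zero uniformly as $t\to\infty$. If $E(R)\to0$, however slowly, then $\veb(t)\to0$ and $g$ converges uniformly to $m$.

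The gain over earlier work is in the decay and not in the regularity. We use fifteen derivatives of the metric, against seven in \cite{L-R2} and three in \cite{S3}. For rapidly decaying data the papers above also give finer asymptotics than \eqref{eq:main1}--\eqref{eq:main2}.

\begin{remark}
The behavior at infinity allowed by \eqref{eq:small} is optimal: the theorem fails if $E(R)$ is replaced by $E(R)/w(R)$, for any positive increasing unbounded $w$. This is the dilation argument used in \cite{S3} for powers $w$. Take asymptotically flat vacuum data on $\R^3$ whose development contains a trapped surface \cite{L-Y}, and is therefore incomplete by Penrose's theorem. Choose coordinates with ${g_0}_{ab}(0)=\delta_{ab}$. After dilation by $\lambda$ we have $E(R)\les\min(1,R/\lambda)$, so $\sup_RE(R)/w(R)\to0$ as $\lambda\to\infty$.
\end{remark}

\begin{remark}
Here are explicit data which satisfy \eqref{eq:small} and are not asymptotically flat in any coordinates. Let $g_0$ be the metric induced on the graph of $a\sqrt{1+r^2}$ in Euclidean $\R^4$, with $a>0$ small. Its scalar curvature is $2a^2Q^{-1}+4a^2Q^{-2}$, where $Q=1+(1+a^2)r^2$. Take $k_0=0$, $\psi_0=0$ and $\psi_1=R(g_0)^{1/2}$. The same choice works for every perturbation of $g_0$, without symmetry, which is much smaller than $a^2$ as a symbol of order zero.
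\end{remark}

\section{Strategy of the proof and plan of the paper}
\subsection{Notations and conventions}
\begin{itemize}
\item $(x^0,x)=(t,x)$ are the wave coordinates, $\pa_\mu=\pa/\pa x^\mu$, $\omega=x/r$ and $\tau=\log t$.
\item $h=g-m$ and $u=(h,\psi)$.
\item $D_\mu=t\pa_\mu$, $\ \Boxr_g=g^{\mu\nu}\pa_\mu\pa_\nu$ and $\cP=t^2\Boxr_g$.
\item Tensors are identified with their components in the wave coordinates. Vector fields and $\cP$ act on each component as on a scalar. The Euclidean norm of the components is $|\cdot|$.
\item Indices are raised, and traces are taken, with $g$.
\item $\xi\odot\zeta=\xi\otimes\zeta+\zeta\otimes\xi$.
\item We may and do assume $\delta\le10^{-4}$. Constants in $\les$ and $O(\cdot)$ depend only on $\delta$. The bootstrap constant $\eta$ is small in terms of $\delta$, and $\ve_0\ll\eta$.
\end{itemize}
The function $\veb$ is nonincreasing, $t^{1/4}\veb(t)$ is nondecreasing, $\veb(1)=\ve$ and $E(R)\le\veb(R)$.

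\subsection{Strategy of the proof}
\noindent{\bf Scaling and damping}

The data supply a perturbation of size $\ve$ at every scale, so we cannot rely on any integrability in $\tau$. On the other hand, the dimensionless energy $t^{-1}\int|\pa\phi|^2dx$ of a free wave decays like $e^{-\tau}$. In the region $r\les t$ the problem therefore resembles a damped system with bounded forcing. We show that the nonlinear terms do not destroy this damping.

\medskip
\noindent{\bf One exact cone}

The light cones of $g$ may lie at distance $\ve t$ from those of $m$. We straighten a single outgoing null hypersurface $\cC$ of $g$ by an auxiliary change of variables, and commute with the scaling and Lorentz fields of the new variables. Let $s$ be the signed distance to $\cC$ divided by $t$. The coefficient of $\pa_s^2$ in the wave operator vanishes on $\cC$, and the wave coordinate condition controls its quotient by $s$. This is all that the commutators require.

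\medskip
\noindent{\bf The weak null condition}

Even for free waves, $\pa_s\phi$ may be as large as $\ve|\log|s||$. A linear term with such a coefficient cannot be absorbed. We show that the components of $h$ tangent to $\cC$ satisfy equations in which no such term occurs, and in which the transversal derivatives of the other components cancel at top order. We can then give the two groups of components slightly different weights $|s|^\gamma$.

\medskip
\noindent{\bf The regularity of the cone}

The weights must increase with $s$, so in the exterior they vanish on $\cC$ and the energy flux through $\cC$ is lost. Yet that flux is needed to estimate $\cC$ at top order. Only one component of $h$ enters the linearized eikonal equation. By the wave coordinate condition all of its derivatives are better than the energy suggests, and we recover its flux by a separate estimate. Once the exterior is controlled, we treat the interior with two fewer derivatives, after subtracting the traces on $\cC$.

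\medskip
\noindent{\bf Sources of the method}

The use of the wave coordinate condition and of the weak null structure, and the combination of weighted energy estimates with integration along outgoing rays, come from \cite{L-R1,L-R2}. The vector field method is Klainerman's \cite{Kl}. Weights which produce a space-time integral of tangential derivatives go back to Alinhac \cite{A2}, and the correction $f\,D\theta$ in Section \ref{sec:energy} is a version of his good unknown \cite{A1}. Weights depending on the component are used in \cite{H-V,Ke}. Solutions which are rough only across a null hypersurface were studied by Luk--Rodnianski \cite{Lu-R}. Scale-invariant estimates up to a cone appear in Rodnianski--Shlapentokh-Rothman \cite{R-S} and in \cite{S2}, where a small loss like that in \eqref{eq:main2} also occurs. The function $\veb$ is modeled on frequency envelopes; a similar weight is used in \cite{S-W}.

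\medskip
In {\bf Section 3} we write down the reduced equations and solve them far from the cone. {\bf Sections 4--6} introduce the cone and the vector fields and exploit the wave coordinate condition. {\bf Sections 7--8} contain estimates for scalar equations. {\bf Sections 9--11} contain the bootstrap argument. Commutators, some elementary inequalities and geodesic completeness are treated in {\bf Appendices A--C}.

\section{The reduced Einstein equations}
For a tensor $U_{\alpha\mu\nu}$ symmetric in $\mu,\nu$, put $\Gamma(U)_{\mu\alpha\beta}=\frac12(U_{\alpha\mu\beta}+U_{\beta\mu\alpha}-U_{\mu\alpha\beta})$. Let $F(U,U')$ be the symmetric bilinear map with
\begin{equation}\label{eq:F}
F(U,U)_{\mu\nu}=2\,U^{\alpha}{}_{\mu}{}^{\beta}\,U_{\alpha\nu\beta}-2\,\Gamma(U)_\mu{}^{\alpha\beta}\,\Gamma(U)_{\nu\alpha\beta}.
\end{equation}
\begin{prop}
In wave coordinates the equations \eqref{eq:E} read
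\begin{equation}\label{eq:red}
\Boxr_gh=F(\pa h,\pa h)-2\,d\psi\otimes d\psi,\qquad\Boxr_g\psi=0 .
\end{equation}
\end{prop}
\begin{proof}
We have $\square_g=\Boxr_g$ on scalars. Bochner's formula for the wave functions $x^\mu,x^\nu$ gives $\Boxr_gg^{\mu\nu}=2\Gamma^{\mu\alpha\beta}\Gamma^\nu{}_{\alpha\beta}+2R^{\mu\nu}$. Insert this in the matrix identity $\Boxr_gg=-g(\Boxr_gg^{-1})g+2g^{\alpha\beta}\pa_\alpha g\,g^{-1}\pa_\beta g$.
\end{proof}
This is a standard form of the reduced equations, see \cite{L+}. We abbreviate \eqref{eq:red} as $\cP u=\bF(Du,Du)$, with $\bF$ symmetric and bilinear. At $t=0$ we prescribe
$$
g_{00}=-1,\quad g_{0i}=0,\quad g_{ij}={g_0}_{ij},\quad\pa_tg_{ij}=-2{k_0}_{ij},\quad\psi=\psi_0,\quad\pa_t\psi=\psi_1,
$$
and we determine $\pa_tg_{0\mu}$ from \eqref{eq:wave}. We use the following classical facts \cite{CB,H-K-M,Ri}.
\begin{itemize}
\item[(L1)] Sufficiently small data in $H^{15}\times H^{14}$ produce a solution of \eqref{eq:red} for $0\le t\le3$, whose norm is at most a constant times that of the data. Smoothness propagates, and solutions are unique in domains of dependence.
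\item[(L2)] For the data above, a solution of \eqref{eq:red} satisfies \eqref{eq:wave}, and hence \eqref{eq:E}.
\item[(L3)] A smooth solution can be continued locally as long as $h$ stays small and $\pa u$ stays bounded.
\end{itemize}
No bound on $\pa^2u$ is needed in (L3), because the coefficients of $\Boxr_g$ depend on $h$ alone. The Moser inequalities then bound the growth of every Sobolev energy in terms of $\sup|\pa u|$.

\begin{lemma}\label{lem:far}
The solution exists in $\{0\le t\le3\}\cup\{0\le t\le\frac23r\}$, and there
$$
|h|+\sum_{1\le j\le13}(1+r)^j|\pa^ju|\les\veb(1+r).
$$
\end{lemma}
\begin{proof}
Let $R=|x|\ge4$ and $t\le\frac23R$. For small $h$, the past of $(t,x)$ meets the initial slice inside the ball $B(x,\frac34R)$. Subtract a constant from $\psi$, cut off the data between $B(x,\frac45R)$ and $B(x,\frac9{10}R)$, and rescale by $R$. The new data are $O(\veb(R))$ in $H^{15}\times H^{14}$. Now apply (L1) and the embedding $H^{15}\subset C^{13}$, using the equation for the time derivatives. The set $\{t\le3,\ r\le5\}$ is treated in the same way without rescaling. The local solutions agree by uniqueness.
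\end{proof}

\section{The outgoing cone and the null decomposition}\label{sec:cone}
From now on $u$ is a smooth solution on $[0,T]\times\R^3$, $T\ge3$, which agrees with that of Lemma \ref{lem:far}. We suppose that the outgoing null hypersurface $\cC$ from $\{t=1,\ r=1\}$ is a smooth graph $r=te^{\sigma(\tau,\omega)}$ for $1\le t\le T$, and that $h$, $\sigma$ and the first derivatives of $\sigma$ are small.

Fix a smooth function $\chi=\chi(|z|)$ equal to $0$ for $|z|\le\frac14$ and to $1$ for $|z|\ge\frac12$. Introduce new variables by
\begin{equation}\label{eq:coord}
x=e^{\chi\sigma}y,\qquad y=tz,\qquad s=|z|-1,\qquad q=ts=|y|-t .
\end{equation}
Then $\cC=\{s=0\}$. We work in $\cD=\{0\le\tau\le\log T,\ |z|\le2\}$, since Lemma \ref{lem:far} covers the rest of the slab. The {\it exterior} is $\cD_+=\cD\cap\{s\ge0\}$, the {\it interior} is $\cD_-=\cD\cap\{s\le0\}$, and the {\it core} is $\cD\cap\{s<-\frac12\}$.

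With $\pa_s$ taken at fixed $(\tau,\omega)$, define
$$
\ell=dq,\qquad L^\mu=g^{\mu\nu}\ell_\nu,\qquad\Xi=g^{\mu\nu}\ell_\mu\ell_\nu,\qquad N=\chi\pa_s=t\,n^\mu\pa_\mu .
$$
Since $\cC$ is null, $\Xi$ vanishes on $\cC$. Hence the function
$$
\kappa=\chi\,\Xi/s
$$
is smooth. Outside the core we have $q=re^{-\sigma}-t$, so
\begin{equation}\label{eq:ell}
\ell_0=-1-|z|\pa_\tau\sigma,\qquad\ell_i=e^{-\sigma}(\omega_i-r\pa_i\sigma),\qquad\ell(n)=1 .
\end{equation}
Here $r\pa_i\sigma$ is the gradient of $\sigma$ on the unit sphere and is independent of $s$.

For a covector $\xi$ put $\Pi\xi=\xi-\xi(n)\ell$. On 2-tensors $\Pi$ acts on both indices, and on scalars it is the identity. Outside the core $\Pi$ is a projection, $\Pi\ell=0$, and every symmetric 2-tensor splits as
\begin{equation}\label{eq:split}
w=\Pi w+\ell\odot\xi,\qquad\xi=w(n,\cdot)-\tfrac12w(n,n)\ell .
\end{equation}
We also set
$$
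\cW(w)=w(L,\cdot)-\tfrac12(\tr w)\,\ell .
$$
In the next lemma $w$ and $w'$ are pairs consisting of a symmetric 2-tensor and a scalar, like $u$. The map $\cW$ acts on the tensor part, and $\ell\odot\xi$ has zero scalar part.

\begin{lemma}\label{lem:alg}
Outside the core,
\begin{align}
|\bF(\ell\otimes w,\ell\otimes w')|&\les|\Pi w||\Pi w'|+|\cW(w)||w'|+|w||\cW(w')|+|\Xi||w||w'|,\label{eq:alg1}\\
|\Pi\bF(\ell\otimes w,\ell\otimes w')|&\les|\cW(w)||\Pi w'|+|\Pi w||\cW(w')|+|\Xi||w||w'| .\label{eq:alg2}
\end{align}
Moreover, for every $U$ and every covector $\xi$,
\begin{equation}\label{eq:alg3}
2\,\Pi\bF\big(U,\ell\otimes(\ell\odot\xi)\big)=\Pi(\xi\odot U_{LL}),\qquad\text{where}\quad(U_{LL})_\nu=U_{\nu\alpha\beta}L^\alpha L^\beta .
\end{equation}
\end{lemma}
\begin{proof}
The scalar parts $\varphi,\varphi'$ of $w,w'$ contribute $-2\varphi\varphi'\,\ell\otimes\ell$ to $\bF(\ell\otimes w,\ell\otimes w')$. This is allowed in \eqref{eq:alg1} and is annihilated by $\Pi$. The scalar part of $U$ does not contribute to \eqref{eq:alg3}. So it suffices to consider $F$.

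If $U'=\ell\otimes(\ell\odot\xi)$, then $\Gamma(U')_{\mu\alpha\beta}=\xi_\mu\ell_\alpha\ell_\beta$. Up to terms with a factor $\ell_\mu$ or $\ell_\nu$, the tensor $2F(U,U')_{\mu\nu}$ therefore equals
$$
2\xi_\mu L^\alpha L^\beta\big(U_{\alpha\nu\beta}-\Gamma(U)_{\nu\alpha\beta}\big)+(\mu\leftrightarrow\nu)=\xi_\mu(U_{LL})_\nu+(\mu\leftrightarrow\nu).
$$
This proves \eqref{eq:alg3}.

Next write $w_L=w(L,\cdot)$ and $(w^2)_{\mu\nu}=w_\mu{}^\alpha w_{\alpha\nu}$. By \eqref{eq:F},
$$
F(\ell\otimes w,\ell\otimes w)=\Xi\,w^2-w_L\otimes w_L+\ell\odot(w^2)_L-\tfrac12w^{\alpha\beta}w_{\alpha\beta}\,\ell\otimes\ell .
$$
Substitute $w_L=\frac12(\tr w)\ell+\cW(w)$ and polarize. This gives
\begin{equation}\label{eq:P}
F(\ell\otimes w,\ell\otimes w')=P(w,w')\,\ell\otimes\ell+O\big(|\cW(w)||w'|+|w||\cW(w')|+|\Xi||w||w'|\big),
\end{equation}
where $P(w,w')=\frac14\tr w\,\tr w'-\frac12w^{\alpha\beta}w'_{\alpha\beta}$ is the form of \cite{L-R1}. A direct calculation shows that
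$$
P(w,\ell\odot\xi)=-\xi^\alpha\cW(w)_\alpha,\qquad\cW(\ell\odot\xi)=\Xi\,\xi .
$$
Thus \eqref{eq:alg1} follows from \eqref{eq:split} and \eqref{eq:P}. Finally $(\ell\otimes w)_{LL}$ is a multiple of $\ell$, so \eqref{eq:alg3} and \eqref{eq:split} give
$$
\Pi F(\ell\otimes w,\ell\otimes w')=\Pi F(\ell\otimes\Pi w,\ell\otimes\Pi w').
$$
Applying \eqref{eq:P} to the right hand side proves \eqref{eq:alg2}.
\end{proof}

\section{Vector fields and norms}\label{sec:vf}
Let $\nabla$ denote any of $\pa_\tau,\pa_{z^i}$ in the coordinates $(\tau,z)$. Let $Z$ denote any of the scaling and Lorentz fields of the variables $(t,y)$:
$$
\pa_\tau,\qquad\Omega_{ij}=z^i\pa_{z^j}-z^j\pa_{z^i},\qquad\Omega_{0i}=z^i\pa_\tau+(\delta^{ij}-z^iz^j)\pa_{z^j}.
$$
Let $X$ denote any of $\pa_\tau,\Omega_{ij}$. Outside the core, the families $\{Z\}$ and $\{X,s\pa_s\}$ span the same module over the smooth functions of $z$. In the core the fields $Z$ span all directions. Products are written $Z^I,X^I$, and $|Z\phi|$, $|Z^2\phi|$ include a sum over the fields.

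We write $c$ for any fixed smooth function of $(z,h,\sigma,X\sigma)$, and $b$ for one which vanishes when $(h,\sigma,X\sigma)=0$. We write $B$ for a function $b+c(z)\kappa$. Finite sums are understood in expressions such as $c\,Zh$. Because of the cut-off $\chi$, none of our expressions involves $\sigma$ where $|z|\le\frac14$.

By \eqref{eq:coord}, $D=c\nabla$ and $|D\phi|\approx|\nabla\phi|$. The fields $\bar D_\mu=D_\mu-\ell_\mu N$ annihilate $q$ outside the core, while $|Zq|\les|q|$. Therefore
\begin{equation}\label{eq:D}
D\phi=\ell\,N\phi+\bar D\phi,\qquad\bar D\phi=\Pi D\phi=c\,Z\phi,\qquad|Z\phi|\approx|\bar D\phi|+|s||D\phi|
\end{equation}
for scalar functions $\phi$. We use the pointwise quantities
\begin{gather*}
a_k=\sum_{|I|\le k}|DZ^Iu|,\qquad\bar a_k=\sum_{|I|\le k}|\Pi NZ^Iu|,\qquad\sigma_k=\sum_{|I|\le k}|X^I\sigma|,\\
p_k=|h|+\sum_{1\le|I|\le k+1}|Z^Iu|,\qquad\tilde p_k=p_k+\sum_{|I|\le k}|Z^I\kappa|+\sigma_{\min(k+2,13)},
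\end{gather*}
and we put $a_{-1}=0$. None of them contains $\psi$ undifferentiated.

Let $\varrho=|s|+e^{-\tau}=(1+|q|)/t$ and $\delta_k=\frac12\,6^{k-6}\delta$. {\bf Until the end of Section \ref{sec:decayE} we assume the a priori bounds}
\begin{equation}\label{eq:boot}
p_7+\sigma_8\le\eta,\qquad\varrho^{2\delta_k}a_k+\varrho^{\delta_k}\bar a_k\le\eta\quad(0\le k\le6)\qquad\text{in }\cD .
\end{equation}
In particular $a_6\les\eta|s|^{-\delta}$, and
\begin{equation}\label{eq:Lambda}
\Lambda_k:=1+\eta^{-1}a_{\min(k-1,6)}\les|s|^{-\delta}.
\end{equation}
When at most $13$ derivatives are distributed over a product, at most one factor receives more than $6$. The chain rule therefore gives
\begin{equation}\label{eq:chain}
|Z^Jb|\les p_{|J|}+\sigma_{|J|+1},\qquad|Z^Jc|\les1+p_{|J|}+\sigma_{|J|+1},\qquad|J|\le12 .
\end{equation}
For $|J|\le7$ these are $O(\eta)$ and $O(1)$ respectively.

Given $\tau_1=\log t_1\le\log T$ and one of the regions $\cD_\pm$, we set
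$$
\|f\|_\gamma^2=\int_{\cD_\pm\cap\{\tau\le\tau_1\}}e^{\frac34(\tau-\tau_1)}|s|^{2\gamma}|f|^2\,dz\,d\tau .
$$
These norms decrease as $\gamma$ increases. The $L^2$ norm on $\cC\cap\{\tau\le\tau_1\}$ with respect to $e^{\frac34(\tau-\tau_1)}d\omega\,d\tau$ is $\|f\|_\cC$. The $L^2$ norm with the same exponential weight on the parts $\{\tau=0\}$ and, for $\cD_+$, $\{s=1\}$ of the boundary is $\|f\|_{\rm in}$. Since $t^{1/4}\veb(t)$ is nondecreasing,
\begin{equation}\label{eq:env}
e^{-\frac34\tau_1}\ve^2+\int_0^{\tau_1}e^{\frac34(\tau-\tau_1)}\veb(e^\tau)^2\,d\tau\les\veb(t_1)^2 .
\end{equation}

We end this section by comparing $\cP$ with the flat operator $\cP_0=t^2(-\pa_t^2+\triangle_y)$ of the variables $(t,y)$. In the coordinates $(\tau,s,\omega)$,
\begin{equation}\label{eq:P0}
\cP_0=-\pa_\tau^2+\pa_\tau+2|z|\pa_\tau\pa_s+(1-|z|^2)\Big(\pa_s^2+\frac2{|z|}\pa_s\Big)+\frac1{|z|^2}\triangle_\omega .
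\end{equation}

\begin{lemma}\label{lem:op}
With $r\pa_r=x^i\pa_i=c\nabla$, we have
\begin{equation}\label{eq:op}
\cP=\cP_0+B\,\nabla Z+B\,\nabla-(\chi\cP\sigma)\,r\pa_r,\qquad\chi\cP\sigma=c\,XX\sigma+c\,X\sigma .
\end{equation}
\end{lemma}
\begin{proof}
The second formula holds because $\sigma$ is a function of $\log t$ and $x/r$. Let $G^{\alpha\beta}$ be the inverse metric in the coordinates $(y^0,y)=(t,y)$, so that $G-m=b$. Put $\cP'=t^2G^{\alpha\beta}\pa_{y^\alpha}\pa_{y^\beta}$. The chain rule and \eqref{eq:coord} give
$$
\cP'\phi=\cP\phi+(\cP'x^i)\pa_i\phi=\cP\phi+(\chi\cP'\sigma)\,r\pa_r\phi+b\nabla\phi .
$$
Taking $\phi=\sigma$ and using $\pa_r\sigma=0$, we find $\chi\cP'\sigma=\chi\cP\sigma+b$.

Next, $t\pa_{y^\alpha}=(\pa q/\pa y^\alpha)N+c(z)Z$, and $dq$ is null for the flat metric of the variables $(t,y)$. Hence $\cP'-\cP_0=\Xi N^2+b\nabla Z+b\nabla$. Finally $\Xi N^2=\kappa\,\pa_s\circ(sN)-\kappa N$, and $sN=c(z)Z$.
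\end{proof}

\section{Consequences of the wave coordinate condition}\label{sec:gauge}
\begin{lemma}\label{lem:gauge}
Outside the core $\cW(Nh)=c\,Zh$, and for $|I|=k\le12$,
\begin{equation}\label{eq:gaugeI}
|\cW(NZ^Ih)|\les a_{k-1}+p_k+\eta\Lambda_k\tilde p_k .
\end{equation}
\end{lemma}
\begin{proof}
The identity follows on inserting \eqref{eq:D} in \eqref{eq:wave}. Apply $Z^I$ to it and use $[Z,\nabla]=c(z)\nabla$. We find that $\cW(NZ^Ih)$ is a sum of terms $Z^Jc\,\nabla Z^Kh$ with $|K|<k$ and terms $Z^Jc\,Z^KZh$, where $|J|+|K|\le k$. If $|J|\le7$, they are $O(a_{k-1}+p_k)$. Otherwise $|K|\le4$, and we use \eqref{eq:boot}--\eqref{eq:chain}.
\end{proof}

\begin{lemma}\label{lem:kappa}
We have
\begin{equation}\label{eq:kappa1}
\sup_\cD\sum_{|J|\le7}|Z^J\kappa|\les\sup_\cD(p_7+\sigma_8)\le\eta,\qquad|\Xi|+|Z\Xi|\les\eta|s|\quad\text{outside the core},
\end{equation}
and $|\Xi|\les\eta$ in the core. In each of the regions $\cD_\pm$, for $k\le12$,
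\begin{equation}\label{eq:kappa2}
\|\tilde p_k\|_{-1/4}\les\|p_k\|_{-1/4}+\|\sigma_{13}\|_\cC .
\end{equation}
Outside the core,
\begin{equation}\label{eq:LL}
|(Nh)(L,L)|\les p_0,\qquad\big|D\big((Nh)(L,L)\big)\big|\les\eta|s|^{-\delta}.
\end{equation}
\end{lemma}
\begin{proof}
In the core $|\Xi|\les|h|+\sigma_1$ and $\kappa$ is of type $b$, so \eqref{eq:chain} suffices. Outside the core, Lemma \ref{lem:gauge} gives
\begin{equation}\label{eq:LLid}
(Nh)(L,L)=\tfrac12\Xi\,\tr Nh+c\,Zh .
\end{equation}
By \eqref{eq:ell}, $N\Xi=-(Nh)(L,L)-2L^0\pa_\tau\sigma$. Also $N\sqrt{|\det g|}=\frac12\sqrt{|\det g|}\,\tr Nh$. The terms containing $\tr Nh$ cancel in the derivative of the product:
$$
H:=N\big(\sqrt{|\det g|}\;\Xi\big)=c\,Zh+c\,X\sigma .
$$
Since $\Xi=0$ at $s=0$, it follows that
$$
\sqrt{|\det g|}\;\kappa(\tau,s,\omega)=\int_0^1H(\tau,\lambda s,\omega)\,d\lambda .
$$
This averaging operator commutes with $X$ and $s\pa_s$, and it is bounded on $L^\infty$. It is also bounded on $L^2(|s|^{-1/2}ds)$ over $[0,1]$ and over $[-\frac12,0]$, because $H\mapsto H(\lambda\,\cdot)$ has norm at most $\lambda^{-1/4}$. By \eqref{eq:chain}, $|Z^JH|\les p_{|J|}+\sigma_{|J|+1}$ for $|J|\le12$. Now \eqref{eq:kappa1} and \eqref{eq:kappa2} follow from the product rule and $\Xi=s\kappa$.

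The first bound in \eqref{eq:LL} follows from \eqref{eq:LLid} and $|sNh|\les|Zh|$. For the second, \eqref{eq:D} and \eqref{eq:kappa1} give $|D\Xi|\les\eta$ and $|\Xi||D\tr Nh|\les\eta|Z\tr Nh|$. So the derivative of the right hand side of \eqref{eq:LLid} is $O(a_1)$.
\end{proof}

\section{Energy estimates for scalar waves}\label{sec:energy}
\begin{prop}\label{prop:energy}
Let $\phi,f,\theta$ be smooth scalar functions, and put
$$
V=D\phi-f\,D\theta,\qquad G=\cP\phi-f\,\cP\theta .
$$
{\rm(i)} In $\cD_+$, for $\delta\le\gamma\le\frac19$,
$$
\|V\|_\gamma+\|\Pi V\|_{\gamma-1/2}\les\|V\|_{\rm in}+\|G\|_\gamma+\big\|\,|Zf||D\theta|\,\big\|_{\gamma-1/2}.
$$
{\rm(ii)} In $\cD_-$ the same estimate holds for $-\frac19\le\gamma\le-\delta$, if $f=0$ and $\phi$ vanishes on $\cC$.

\noindent{\rm(iii)} In $\cD_+$,
$$
\|\Pi V\|_\cC\les\|V\|_{\rm in}+\|V\|_{-1/20}+\big\|\,|G|+|Df||D\theta|\,\big\|_{1/20}.
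$$
\end{prop}
\begin{proof}
For covectors $\xi,V,W$ define
$$
Q_\xi(V,W)=\xi_0V^\alpha W_\alpha-\xi^\alpha V_\alpha W_0-\xi^\alpha W_\alpha V_0 .
$$
Then $Q_{dt}(V,V)=-g^{00}V_0^2+g^{ij}V_iV_j\approx|V|^2$ and $Q_\ell(\ell,W)=-\Xi W_0$. Since $|\Xi|\les\eta|s|$, the second identity gives
\begin{equation}\label{eq:Q1}
|Q_\ell(V,W)|\les(|\Pi V|+|s||V|)\,|W| .
\end{equation}
As $L^0\approx1$, there is a null covector $\ell'=\ell+O(\eta|s|)\,dt$, and its dual vector $L'$ is future directed. The quadratic form $-Q_{\ell'}$ is twice the usual energy-momentum tensor evaluated on $L'$ and $\pa_t$. It is nonnegative, and its kernel is $\R\ell'$. Hence, for some $c_0>0$,
\begin{equation}\label{eq:Q2}
-Q_\ell(V,V)\ge c_0|\Pi V|^2-C\eta|s||V|^2
\end{equation}
outside the core. In the core the same holds with $c_0=0$.

Let $v=t^{-1}V=d\phi-f\,d\theta$ and $J^\alpha=Q_{dx^\alpha}(v,v)$. Because $Q_{dx^\alpha}(\pa_\alpha d\phi,W)=-W_0\Boxr_g\phi$, we have
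$$
t^3\pa_\alpha J^\alpha=-2GV_0-2Q_{Df}(D\theta,V)+(D_0g^{\alpha\beta})V_\alpha V_\beta-2(D_\alpha g^{\alpha\beta})V_\beta V_0 .
$$
In the last two terms write $D_\mu g^{\alpha\beta}=-\ell_\mu(Nh)^{\alpha\beta}+O(\eta)$ and $V=V(n)\ell+\Pi V$. Unless a factor $\Pi V$ is present, $Nh$ occurs only through $(Nh)(L,L)=O(\eta)$. Thus
\begin{equation}\label{eq:div}
t^3\pa_\alpha J^\alpha=-2GV_0-2Q_{Df}(D\theta,V)+O\big(\eta|V|^2+\eta|s|^{-\delta}|V||\Pi V|\big).
\end{equation}
By \eqref{eq:D} and \eqref{eq:Q1},
\begin{equation}\label{eq:Q3}
|Q_{Df}(D\theta,V)|\les|Zf||D\theta|\big(|s|^{-1}|\Pi V|+|V|\big).
\end{equation}

We use the weight $w=t^{-1/4}|s|^{2\gamma}=t^{-1/4-2\gamma}|q|^{2\gamma}$, for which
\begin{equation}\label{eq:ident}
-\pa_\alpha(wJ^\alpha)=\frac w{t^3}\Big(\big(\tfrac14+2\gamma\big)Q_{dt}(V,V)-\frac{2\gamma}sQ_\ell(V,V)-t^3\pa_\alpha J^\alpha\Big).
\end{equation}
Note that $wt^{-3}dx\,dt\approx e^{\frac34\tau}|s|^{2\gamma}dz\,d\tau$. In (i) and (ii) we have $\frac14+2\gamma\ge\frac1{36}$ and $\gamma/s>0$. By \eqref{eq:Q2}, the first two terms in the bracket dominate a positive multiple of $|V|^2+|s|^{-1}|\Pi V|^2$. This absorbs the error term in \eqref{eq:div}.

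Integrate \eqref{eq:ident} over the region up to $t=t_1$. The boundary term at $t=t_1$ has a favorable sign. Those at $\tau=0$ and $s=1$ are bounded by $t_1^{3/4}\|V\|_{\rm in}^2$, up to a constant. In (i) there is no term on $\cC$, since $w$ vanishes there. In (ii) we have $\Pi V=\bar D\phi=O(|q|)$, so the term on $\{q=-\zeta\}$ is $O(\zeta^{1+2\gamma})$ and disappears as $\zeta\to0$. Now (i) and (ii) follow from \eqref{eq:Q3} and the Cauchy--Schwarz inequality.

For (iii) take $\gamma=0$. By \eqref{eq:Q2}, the boundary term on $\cC$ has a favorable sign and controls $t_1^{3/4}\|\Pi V\|_\cC^2$. Bound \eqref{eq:div} by $C(|G|+|Df||D\theta|+s^{-\delta}|V|)|V|$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Decay estimates for scalar waves}\label{sec:transport}
The next estimates cost one vector field, but they allow better weights at $\cC$.
\begin{prop}\label{prop:transport}
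{\rm(i)} In $\cD_+$, for $-\frac19\le\gamma\le0$,
$$
\|D\phi\|_\gamma\les\|D\phi\|_{\rm in}+\big\|\,|\cP\phi|+|Z\phi|+|Z^2\phi|\,\big\|_\gamma .
$$
{\rm(ii)} For $\delta_0\le\nu\le\delta$,
$$
\sup_\cD\varrho^\nu|D\phi|\les\sup_{\cD\cap\{\tau=0\}}|D\phi|+\sup_\cD\varrho^\nu\big(|\cP\phi|+|Z\phi|+|Z^2\phi|\big).
$$
\end{prop}
\begin{proof}
By \eqref{eq:D} it suffices to estimate $w=N\phi$ outside the core. There \eqref{eq:P0} gives
$$
\cP_0\phi=2(\pa_\tau-s\pa_s)w+O(|Z\phi|+|Z^2\phi|).
$$
Also $\nabla Z\phi=c(z)Zw+O(|w|+|Z\phi|+|Z^2\phi|)$. So \eqref{eq:op} implies
\begin{equation}\label{eq:Y}
|Yw|\les\eta|w|+|\cP\phi|+|Z\phi|+|Z^2\phi|,\qquad Y=\pa_\tau-s\pa_s+B\,Z .
\end{equation}
Here $|B|+|ZB|\les\eta$, by \eqref{eq:chain} and \eqref{eq:kappa1}.

The field $Y$ is tangent to $\cC$. With respect to $ds\,d\omega\,d\tau$,
$$
-\operatorname{div}\big(e^{\frac34\tau}s^{2\gamma}Y\big)=\big(\tfrac14+2\gamma+O(\eta)\big)e^{\frac34\tau}s^{2\gamma}.
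$$
Multiply by $w^2$, integrate by parts over $\cD_+\cap\{\tau\le\tau_1\}$ and use \eqref{eq:Y}. This gives (i). There is no boundary term at $s=0$, since $1+2\gamma>0$.

For (ii), note that $Y\tau=1+O(\eta)$ and $Y\varrho=-(1+O(\eta))\varrho$. For $\eta\ll\delta_0$ we obtain
$$
Y(\varrho^\nu|w|)\le-\tfrac\nu2\varrho^\nu|w|+C\varrho^\nu\big(|\cP\phi|+|Z\phi|+|Z^2\phi|\big).
$$
Followed backwards from a point with $|s|<\frac12$, an integral curve of $Y$ reaches $\{\tau=0\}$ or $\{|s|=\frac12\}$. For $|s|\ge\frac12$ we have $|w|\les|Z\phi|$. Integration along the curve proves (ii).
\end{proof}

\section{The bootstrap theorem and beginning of the proof}\label{sec:boot}
\begin{theorem}\label{thm:boot}
Let $\eta$ be sufficiently small, let $\ve\le\eta$, and assume \eqref{eq:boot}. Then in $\cD$, with constants independent of $T$ and $\eta$,
\begin{align}
p_7+\sigma_8&\les\veb(t),\label{eq:imp1}\\
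\varrho^{2\delta_k}a_k+\varrho^{\delta_k}\bar a_k&\les\ve,\qquad0\le k\le6 .\label{eq:imp2}
\end{align}
\end{theorem}

We first show that this implies Theorem \ref{thm:main}. By \eqref{eq:ell}, the equation $\Xi=0$ on $\cC$ has the form
\begin{equation}\label{eq:eik}
2(\pa_\tau\sigma+\sigma)={\cal N}(\omega,h,\sigma,X\sigma),\qquad\sigma|_{\tau=0}=0,
\end{equation}
where ${\cal N}$ is smooth and
\begin{equation}\label{eq:N}
{\cal N}=O(|h|+\sigma_1^2),\qquad\pa{\cal N}/\pa h_{\mu\nu}=-L^\mu L^\nu .
\end{equation}
This is a Hamilton--Jacobi equation for $\sigma$. By Lemma \ref{lem:far} and the method of characteristics, it has a smooth solution for $1\le t\le3$, and
\begin{equation}\label{eq:start}
p_7+\sigma_8+a_6\les\ve\qquad\text{for }1\le t\le3 .
\end{equation}
So \eqref{eq:boot} holds with $T=3$.

Let $T^*$ be the supremum of the times $T$ for which $u$ and $\sigma$ exist and satisfy \eqref{eq:boot}. If $\ve_0\ll\eta$, Theorem \ref{thm:boot} gives \eqref{eq:boot} with $\eta/2$ in place of $\eta$ for $t<T^*$. Suppose that $T^*<\infty$. Then $\pa u$ is bounded, since $\varrho\ge1/T^*$. By (L3) and Lemma \ref{lem:far}, $u$ extends smoothly beyond $T^*$. Since $\sigma$ is bounded in $C^2$, the characteristics of \eqref{eq:eik} do not focus at $T^*$, and $\sigma$ extends as well. By continuity \eqref{eq:boot} holds a little beyond $T^*$, which is a contradiction.

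Thus $T^*=\infty$. In $\cD$ we have $t\varrho\approx1+|r-te^\sigma|$, so \eqref{eq:main1}--\eqref{eq:main2} follow from \eqref{eq:imp1}--\eqref{eq:imp2} and Lemma \ref{lem:far}. Time reversal gives the solution for $t\le0$. Geodesic completeness is proved in Appendix C. Since $h$ is uniformly small, $\{t=0\}$ is a Cauchy surface. A timelike complete space-time has no proper extension, so this is the maximal development.

It remains to prove Theorem \ref{thm:boot}.

\subsection{Estimates for the inhomogeneous terms}
For $|I|\le11$ define, in $\cD$,
$$
\cF_I=\cP Z^Iu,\qquad\bar\cF_I=\cP(\Pi Z^Iu).
$$
For $|I|=12$ these expressions would contain fourteen derivatives of $\sigma$. In that case we work only in $\cD_+$, and define instead
$$
\cF_I=\cP Z^Iu-(r\pa_ru)\,\cP Z^I\sigma,\qquad\bar\cF_I=\cP(\Pi Z^Iu)-(\Pi\,r\pa_ru)\,\cP Z^I\sigma .
$$

\begin{prop}\label{prop:source}
Let $|I|=k\le12$ and $\cR_k=\eta\Lambda_k^2(a_{k-1}+\tilde p_k)+\eta|s|^{1/2}a_k$. Then
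\begin{align}
|\cF_I|&\les\eta\,a_k+\bar a_0\,\bar a_k+\cR_k,\label{eq:source1}\\
|\bar\cF_I|&\les\eta\,\bar a_k+p_k+\cR_k .\label{eq:source2}
\end{align}
\end{prop}
The point of \eqref{eq:source2} is that $\eta a_k$ does not appear in it.
\begin{proof}
Let $\phi=Z^Iu$. The matrix $\Pi$ is a smooth function of $(z,\sigma,X\sigma)$, so $|D\Pi|+|\cP\Pi|\les1$. By \eqref{eq:D}, with $D_L=L^\mu D_\mu$,
\begin{equation}\label{eq:Fbar}
\bar\cF_I=\Pi\cF_I+2(D_L\Pi)N\phi+O(p_k).
\end{equation}
For $k=0$ we have $\cF_I=\bF(Du,Du)$. For $k\ge1$, Lemma \ref{lem:comm} of Appendix A gives
$$
\cF_I=2\bF(Du,D\phi)+\sum_{|K|=k}O(\eta)\,\nabla Z^Ku+O(\cR_k),
$$
where the coefficients $O(\eta)$ are {\it scalar} functions. In the core $a_k\les p_k$, and both estimates follow. We now work outside the core. The sum over $K$ is $O(\eta a_k)$, and its projection by $\Pi$ is $O(\eta\bar a_k+\eta p_k)$. Both are acceptable.

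Expand the remaining term using \eqref{eq:D}. Up to $O(\cR_k)$, it equals
\begin{equation}\label{eq:mainterms}
j\,\bF(\ell\otimes Nu,\ell\otimes N\phi)+2\bF(\bar Du,\ell\otimes N\phi),
\end{equation}
with $j=1$ for $k=0$ and $j=2$ for $k\ge1$. Indeed, the discarded term is $\bF(\bar Du,\bar Du)=O(\eta p_0)$ in the first case, and $2\bF(Du,\bar D\phi)=O(\eta\Lambda_kp_k)$ in the second.

We apply Lemma \ref{lem:alg} to the first term of \eqref{eq:mainterms}. By Section \ref{sec:gauge},
$$
|\cW(Nu)|\les\eta,\qquad|\Xi||Nu||N\phi|\les\eta|s|^{1/2}a_k,\qquad|Nu||\cW(N\phi)|\les\cR_k\quad(k\ge1).
$$
For $k=0$ we have $N\phi=Nu$, and the first of these bounds replaces the third. Hence this term is $O(\bar a_0\bar a_k+\eta a_k+\cR_k)$, and its projection is $O(\eta\bar a_k+\cR_k)$. The second term of \eqref{eq:mainterms} is $O(\eta a_k)$. This proves \eqref{eq:source1}.

By \eqref{eq:Fbar}, to prove \eqref{eq:source2} it remains to estimate
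\begin{equation}\label{eq:cancel}
2\,\Pi\bF(\bar Du,\ell\otimes N\phi)+2(D_L\Pi)N\phi .
\end{equation}
Split $N\phi=\Pi N\phi+\ell\odot\xi$ as in \eqref{eq:split}, so that $|\xi|\les a_k$. When $h$ and $\sigma$ vanish identically, $L=\pa_t+\pa_r$ and $\Pi$ depends only on $\omega$. Hence $|D_L\Pi|\les\eta$, and the part $\Pi N\phi$ contributes $O(\eta\bar a_k)$ to \eqref{eq:cancel}.

For the other part, differentiate the identity $\Pi(\ell\odot\xi)=0$ with $\xi$ held constant. This gives $(D_L\Pi)(\ell\odot\xi)=-\Pi(\xi\odot D_L\ell)$. Since $\ell$ is closed, we also have
$$
D_\nu\Xi=-(D_\nu h)(L,L)+2D_L\ell_\nu .
$$
By \eqref{eq:alg3}, the contribution of $\ell\odot\xi$ to \eqref{eq:cancel} is therefore
$$
\Pi\Big(\xi\odot\big((\bar Dh)(L,L)-2D_L\ell\big)\Big)=-\Pi\big(\xi\odot\bar D\Xi\big).
$$
By \eqref{eq:kappa1} this is $O(\eta|s|a_k)$, which completes the proof.
\end{proof}

\section{Energy estimates for the Einstein equations}\label{sec:energyE}
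Define the exponents
$$
\gamma_k=-\tfrac1{10}+4k\delta\quad(0\le k\le11),\qquad\gamma_{12}=4\delta .
$$
Let $k_+=12$ and $k_-=10$. With the norms taken in $\cD_\pm$, set
$$
\cG_\pm=\|p_{k_\pm}\|_{-1/4},\qquad\cA_\pm=\sum_{k\le k_\pm}\big(\|a_k\|_{\gamma_k}+\|\bar a_k\|_{\gamma_k-2\delta}\big),\qquad\cS=\|\sigma_{13}\|_\cC .
$$
These are finite, because $u$ and $\sigma$ are smooth and $\cD$ is compact.

\begin{theorem}\label{thm:energy}
Under the assumptions of Theorem \ref{thm:boot}, for every $t_1\in[1,T]$,
$$
\cG_++\cA_++\cS+\cG_-+\cA_-\les\veb(t_1).
$$
\end{theorem}

We begin with the inhomogeneous terms and the boundary values. Put $\cM_\pm=\cG_\pm+\cA_\pm+\cS$. We have $\gamma_k-4\delta\ge\gamma_{k-1}$ and $\gamma_0-4\delta\ge-\frac14$. So \eqref{eq:Lambda} and \eqref{eq:kappa2} give $\|\cR_k\|_{\gamma_k-2\delta}\les\eta\cM_\pm$. Moreover $\|\bar a_0\bar a_k\|_{\gamma_k}\les\eta\|\bar a_k\|_{\gamma_k-2\delta}$. By Proposition \ref{prop:source}, for $|I|=k\le k_\pm$ we obtain
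\begin{equation}\label{eq:L2source}
\|\cF_I\|_{\gamma_k}\les\eta\cM_\pm,\qquad\|\bar\cF_I\|_{\gamma_k-2\delta}\les\eta\cM_\pm+\cG_\pm .
\end{equation}

Equation \eqref{eq:eik} and Lemma \ref{lem:far} give $\sigma_{13}\les\ve$ at $\tau=0$. Lemma \ref{lem:far} and the chain rule give
\begin{equation}\label{eq:inflow}
|h|+\sum_{1\le j\le13}|\nabla^ju|\les
\begin{cases}\ve&\text{on }\{\tau=0\},\\ \veb(t)(1+\sigma_{13})&\text{on }\{s=1\}.\end{cases}
\end{equation}
By \eqref{eq:env}, every norm $\|\cdot\|_{\rm in}$ which occurs below is therefore $O(\veb(t_1)+\eta\cS)$.

\subsection{The exterior region}
Let $\cK=\veb(t_1)+\eta\cM_+$. We show in turn that $\cG_+$, $\cA_+$ and $\cS$ are $O(\cK)$.

For $|I|=12$, apply Proposition \ref{prop:energy}(i) with $\gamma=4\delta$ to each component of
$$
\phi=Z^Iu,\qquad f=r\pa_ru,\qquad\text{with}\quad\theta=Z^I\sigma .
$$
Then $G=\cF_I$. We have $|f|+|Zf|\les\eta s^{-\delta}$ and $|D\theta|\les\sigma_{13}$. Since $\sigma_{13}$ is independent of $s$ and $s^{2\delta-1}$ is integrable,
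\begin{equation}\label{eq:ftheta}
\big\|(|f|+|Zf|)\,|D\theta|\big\|_{2\delta-1/2}\les\eta\cS .
\end{equation}
Using \eqref{eq:L2source}, \eqref{eq:ftheta} and \eqref{eq:D}, we conclude that
$$
\|DZ^Iu\|_{4\delta}+\|ZZ^Iu\|_{-1/4}\les\cK,\qquad|I|=12 .
$$
The Hardy inequality \eqref{eq:hardy}, applied repeatedly, bounds the terms of lower order in $p_{12}$. Hence $\cG_+\les\cK$.

Both right hand sides in \eqref{eq:L2source} are now $O(\cK)$. For $|I|=12$ we repeat the argument with $\Pi\phi$, $\Pi f$ and $\gamma=2\delta$. This gives $\|D(\Pi Z^Iu)\|_{2\delta}\les\cK$. For $|I|=k\le11$ we apply Proposition \ref{prop:transport}(i) to $Z^Iu$ with $\gamma=\gamma_k$, and to $\Pi Z^Iu$ with $\gamma=\gamma_k-2\delta$. The terms $|Z\phi|+|Z^2\phi|$ there are $O(p_{12})$, so they are controlled by $\cG_+$. Since
\begin{equation}\label{eq:abar}
\bar a_k\les\sum_{|I|\le k}|D(\Pi Z^Iu)|+p_k,
\end{equation}
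we obtain $\cA_+\les\cK$. The trace inequality \eqref{eq:trace} then gives
\begin{equation}\label{eq:p11}
\|p_{11}\|_\cC\les\cK .
\end{equation}

\subsection{The cone}
Estimate \eqref{eq:p11} controls twelve derivatives of $h$ on $\cC$. We claim that one component has a thirteenth:
\begin{equation}\label{eq:hidden}
\sum_{|J|=13}\|(X^Jh)(L,L)\|_\cC\les\cK .
\end{equation}
Let $|I|=12$ and $M^{\mu\nu}=L^\mu L^\nu$. We apply Proposition \ref{prop:energy}(iii) with
$$
\phi=M^{\mu\nu}X^Ih_{\mu\nu},\qquad f=M^{\mu\nu}r\pa_rh_{\mu\nu}=|z|(Nh)(L,L),\qquad\theta=X^I\sigma .
$$
The matrix $M$ is of type $c$, and $|\cP h|\les a_0^2$. So the chain rule gives
$$
|ZM|\les1,\qquad|DM|\les s^{-\delta},\qquad|\cP M|\les s^{-2\delta}.
$$
By \eqref{eq:LL}, $|f|\les\eta$ and $|Df|\les\eta s^{-\delta}$. Therefore
$$
|G|+|Df||D\theta|\les|\cF_I|+s^{-2\delta}(a_{12}+p_{12}+\eta\sigma_{13}),
$$
and the norm $\|\cdot\|_{1/20}$ of this expression is $O(\cK)$.

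Next we show that $V$ can be estimated without $a_{12}$. By the definition of $\cW$,
$$
(NX^Ih)(L,L)=L^\mu\,\cW(NX^Ih)_\mu+\tfrac12\Xi\,\tr NX^Ih .
$$
The last term is $O(\eta|sNX^Ih|)=O(p_{12})$, and the first is bounded by \eqref{eq:gaugeI}. Thus
$$
|V|\les|N\phi|+|Z\phi|+\eta\sigma_{13}\les a_{11}+s^{-\delta}(p_{12}+\eta\tilde p_{12}).
$$
Since $\gamma_{11}<-\frac1{20}$, we get $\|V\|_{-1/20}\les\cK$. Proposition \ref{prop:energy}(iii) now gives $\|\Pi V\|_\cC\les\cK$. On $\cC$, by \eqref{eq:D},
$$
|(XX^Ih)(L,L)|\les|X\phi|+p_{11}\les|\Pi V|+\eta\sigma_{13}+p_{11}.
$$
Together with \eqref{eq:p11}, this proves \eqref{eq:hidden}.

Now apply $X^J$, $|J|\le13$, to \eqref{eq:eik}. By \eqref{eq:N}, the derivatives of ${\cal N}$ with respect to $\sigma$ and $X\sigma$ are of type $b$, and the coefficient of $X^Jh$ is $-L\otimes L$. Using \eqref{eq:boot} for the products, we find on $\cC$
$$
\big|(\pa_\tau+1+b\,X)X^J\sigma\big|\les\sum_{|J'|=13}|(X^{J'}h)(L,L)|+p_{11}+\eta\sigma_{13}.
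$$
Multiply by $2e^{\frac34(\tau-\tau_1)}X^J\sigma$ and integrate by parts over $[0,\tau_1]\times S^2$. As $|b|+|Xb|\les\eta$, the coefficient of $\|X^J\sigma\|_\cC^2$ is $2-\frac34+O(\eta)$, and the term at $\tau_1$ is nonnegative. By \eqref{eq:p11} and \eqref{eq:hidden} we conclude that $\cS\les\cK$.

We have shown that $\cM_+\les\veb(t_1)+\eta\cM_+$. For small $\eta$ it follows that
\begin{equation}\label{eq:extdone}
\cG_++\cA_++\cS+\|p_{11}\|_\cC\les\veb(t_1).
\end{equation}

\subsection{The interior region}
All norms $\|\cdot\|_\gamma$ are now taken in $\cD_-$, and $\cK=\veb(t_1)+\eta\cM_-$. For a function $\phi$, let $\phi_\cC(\tau,\omega)$ be its restriction to $\cC$, and let $\langle\phi_\cC\rangle(\tau)$ be the mean of $\phi_\cC$ over $S^2$. Put
$$
\cE\phi=\langle\phi_\cC\rangle+\chi\,\big(\phi_\cC-\langle\phi_\cC\rangle\big).
$$
Let $\phi$ be a component of $Z^Iu$ or of $\Pi Z^Iu$, with $|I|=k\le10$. By the Poincar\'e inequality on $S^2$ and \eqref{eq:extdone},
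$$
\big\|\,|\nabla\cE\phi|+|\nabla^2\cE\phi|\,\big\|_{-1/4}\les\|X\phi\|_\cC+\|X^2\phi\|_\cC\les\|p_{11}\|_\cC\les\veb(t_1).
$$
In particular $\|\cP\cE\phi\|_{-1/4}\les\veb(t_1)$. The function $\phi-\cE\phi$ vanishes on $\cC$, so Proposition \ref{prop:energy}(ii) applies to it. With \eqref{eq:D}, this gives
\begin{equation}\label{eq:int}
\|D\phi\|_\gamma+\|Z\phi\|_{-1/4}\les\veb(t_1)+\|\cP\phi\|_\gamma,\qquad-\tfrac19\le\gamma\le-\delta .
\end{equation}

First take $\phi=Z^Iu$ and $\gamma=\gamma_k$. By \eqref{eq:L2source}, this bounds $\|a_k\|_{\gamma_k}$ and all the differentiated terms in $\cG_-$ by $C\cK$. The undifferentiated term $h$ is then bounded by \eqref{eq:poincare}. Hence $\cG_-\les\cK$.

Next take $\phi=\Pi Z^Iu$ and $\gamma=\gamma_k-2\delta$. By \eqref{eq:L2source} and \eqref{eq:abar}, $\cA_-\les\cK$. Since $\cS\les\veb(t_1)$, we arrive at $\cM_-\les\veb(t_1)+\eta\cM_-$. Absorbing the last term completes the proof of Theorem \ref{thm:energy}.\qed

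\section{Decay estimates for the Einstein equations}\label{sec:decayE}
\subsection{Proof of \eqref{eq:imp1}}
By \eqref{eq:start} we may assume $\tau_1\ge1$. On the interval $[\tau_1-1,\tau_1]$ the exponential weight is comparable to $1$. Let $w$ be a component of $h$ or of $Z^Iu$, $1\le|I|\le8$.

By Theorem \ref{thm:energy} and \eqref{eq:trace}, the functions $X^Jw$, $|J|\le2$, are $O(\veb(t_1))$ in $L^2([\tau_1-1,\tau_1]\times S^2)$, uniformly for $s\in[-\frac12,1]$. The embedding $H^2\subset L^\infty$ in three dimensions gives $|w|\les\veb(t_1)$ outside the core. The same embedding gives $\sigma_8\les\veb(t_1)$. In the core, $|\nabla^jw|\les p_{10}$ for $j\le3$, and we use the embedding $H^3\subset L^\infty$ in four dimensions. This proves \eqref{eq:imp1}.

\subsection{Proof of \eqref{eq:imp2}}
Let
$$
\Theta=\max_{k\le6}\ \sup_\cD\big(\varrho^{2\delta_k}a_k+\varrho^{\delta_k}\bar a_k\big)\le\eta .
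$$
By \eqref{eq:imp1} and \eqref{eq:kappa1}, $p_7+\tilde p_6\les\ve$. We have $\Lambda_0=1$. For $1\le k\le6$ we have $\Lambda_k\les\varrho^{-2\delta_{k-1}}$ and $6\delta_{k-1}=\delta_k$. Also $|s|^{1/2}a_k\les\Theta$. Hence
$$
\varrho^{\delta_k}\cR_k\les\ve+\eta\Theta,\qquad0\le k\le6 .
$$
Furthermore $\bar a_0\bar a_k\les\eta\Theta\varrho^{-2\delta_k}$. For $|I|=k\le6$, Proposition \ref{prop:source} therefore gives
$$
\varrho^{2\delta_k}|\cF_I|+\varrho^{\delta_k}|\bar\cF_I|\les\ve+\eta\Theta .
$$
Apply Proposition \ref{prop:transport}(ii) to $Z^Iu$ with $\nu=2\delta_k$, and to $\Pi Z^Iu$ with $\nu=\delta_k$. The terms $|Z\phi|+|Z^2\phi|$ are $O(p_7)=O(\ve)$. Using \eqref{eq:abar}, we obtain $\Theta\les\ve+\eta\Theta$, and so $\Theta\les\ve$. This proves Theorem \ref{thm:boot}.\qed

\section{Appendix A. Commutators}
\begin{lemma}\label{lem:comm}
Assume \eqref{eq:boot}. Let $1\le|I|=k\le12$, and restrict to $\cD_+$ if $k=12$. Then, with scalar coefficients $O(\eta)$,
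$$
\cF_I=2\bF(Du,DZ^Iu)+\sum_{|K|=k}O(\eta)\,\nabla Z^Ku+O\big(\eta\Lambda_k^2(a_{k-1}+\tilde p_k)\big).
$$
\end{lemma}
\begin{proof}
We have $\cP_0Z=\hat Z\cP_0$, where $\hat X=X$ and $\hat\Omega_{0i}=\Omega_{0i}-2z^i$. With $\cP_1=\cP-\cP_0$, it follows that
$$
\cP Z^Iu=\hat Z^I\bF(Du,Du)+(\cP_1Z^I-\hat Z^I\cP_1)u .
$$
We use repeatedly that $[Z,\nabla]=c(z)\nabla$ and that the fields $Z$ span a Lie algebra.

{\it The semilinear term.} Since $\bF(Du,Du)=c\,\nabla u\,\nabla u$, the difference
$$
\hat Z^I\bF(Du,Du)-2\bF(Du,DZ^Iu)
$$
is a sum of terms $Z^Jc\,\nabla Z^{K_1}u\,\nabla Z^{K_2}u$, with $|J|+|K_1|+|K_2|\le k$ and $|K_1|\le|K_2|<k$. If $|J|\le7$, such a term is $O(\eta\Lambda_ka_{k-1})$, because $|K_1|\le6$. Otherwise $|K_2|\le4$, and by \eqref{eq:chain} the term is $O(\eta\Lambda_ka_{k-1}+\eta^2\Lambda_k^2\tilde p_k)$.

{\it The part $B\nabla Z+B\nabla$ of $\cP_1$.} It produces terms $c(z)\,Z^JB\,\nabla Z^Ku$ with scalar coefficients, where $|J|,|K|\le k$ and $|J|+|K|\le k+1$. If $|J|\le7$, then $Z^JB=O(\eta)$ by \eqref{eq:chain} and \eqref{eq:kappa1}. The term then either belongs to the sum over $|K|=k$ or is $O(\eta a_{k-1})$. If $|J|\ge8$, then $|K|\le5<k$, and the term is $O(\eta\Lambda_k\tilde p_k)$.

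{\it The part $-(\chi\cP\sigma)r\pa_r$ of $\cP_1$.} It produces the term
\begin{equation}\label{eq:top}
Z^I(\chi\cP\sigma)\;r\pa_ru,
\end{equation}
together with terms $Z^{J_1}(\chi\cP\sigma)\,Z^{J_2}c\,\nabla Z^Ku$, where $|J_1|+|J_2|+|K|\le k$ and $|J_1|<k$. By \eqref{eq:op}, the scalar coefficient of $\nabla Z^Ku$ is $O(\eta)$ if $|J_1|+|J_2|\le6$. Otherwise it is $O(\tilde p_k)$ and $|K|\le5<k$. So these terms are estimated as before.

If $k\le11$, then \eqref{eq:top} is $O(\eta\Lambda_k\tilde p_k)$, because $\tilde p_k$ contains $\sigma_{k+2}$. If $k=12$, the definition of $\cF_I$ replaces \eqref{eq:top} by
$$
(Z^I\cP\sigma-\cP Z^I\sigma)\,r\pa_ru .
$$
In $\cD_+$ we have $\cP\sigma=c\,\nabla\nabla\sigma+c\,\nabla\sigma$, where the second order coefficients are those of $\cP$. The first order coefficients of $\cP$ are bounded. The derivatives of $\sigma$ of order fourteen therefore cancel in the bracket. By \eqref{eq:chain}, what remains of the bracket is $O(p_{12}+\sigma_{13})$. So this term too is $O(\eta\Lambda_{12}\tilde p_{12})$.
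\end{proof}

\section{Appendix B. Hardy and trace inequalities}
\begin{lemma}
Let $w$ be smooth. In $\cD_+$,
\begin{equation}\label{eq:hardy}
\|w\|_{-1/4}\les\|Zw\|_{-1/4}+\|w\|_{\rm in}.
\end{equation}
In either region, for each level set $\{s=s_0\}$ in that region with $s_0\ge-\frac12$,
\begin{equation}\label{eq:trace}
\|w(\cdot,s_0,\cdot)\|_\cC\les\|w\|_{-1/4}+\|Nw\|_{1/4}.
\end{equation}
In $\cD_-$,
\begin{equation}\label{eq:poincare}
\|w\|_{-1/4}\les\|w\|_\cC+\|Dw\|_0 .
\end{equation}
\end{lemma}
\begin{proof}
For \eqref{eq:hardy}, apply the Cauchy--Schwarz inequality to
$$
\int_0^1s^{-1/2}w^2\,ds=2w(1)^2-4\int_0^1s^{-1/2}w\,(s\pa_sw)\,ds .
$$
For \eqref{eq:trace}, on each of the intervals $[0,1]$ and $[-\frac12,0]$ we have
$$
|w(s_0)-w(s_1)|^2\le\int|s|^{-1/2}ds\ \int|s|^{1/2}|\pa_sw|^2ds .
$$
We average in $s_1$ and integrate in $(\tau,\omega)$. The same inequality with $s_1=0$ gives the part of \eqref{eq:poincare} outside the core. The Poincar\'e inequality on the unit ball then gives the part in the core.
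\end{proof}

\section{Appendix C. Geodesic completeness}
\begin{prop}
The global solution constructed in Section \ref{sec:boot} is causally geodesically complete.
\end{prop}
\begin{proof}
By time reversal it suffices to consider a future directed, future inextendible causal geodesic $x(\lambda)$ with affine parameter $\lambda$. Since $h$ is small, $t$ increases along it, and the velocity $v=dx/dt$ satisfies $\sum_i(v^i)^2\le1+C\ve$. The quantity $\mathsf e=-g_{0\alpha}\,dx^\alpha/d\lambda$ is comparable to $dt/d\lambda$, and the geodesic equation gives
\begin{equation}\label{eq:geo}
\Big|\frac d{dt}\log\mathsf e\Big|\les|(\pa_th)(v,v)| .
\end{equation}
As $\pa h$ is bounded, the tangent vector stays bounded on bounded intervals of $t$. Hence $t\to\infty$ along the geodesic, which lies in $\{|z|\le2\}$ from some time $\tau_0$ on. Along it $s$ is a Lipschitz function of $\tau$, with derivative $\dot s=O(1)$.

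Outside the core, let $d$ be the distance from $v$ to the line $\R L$. By \eqref{eq:D}, \eqref{eq:LL} and Theorem \ref{thm:boot},
$$
|(D_0h)(v,v)|\les\ve+\ve\varrho^{-\delta}d\les\ve(1+\varrho^{-2\delta}d^2).
$$
Let $\ell'$ and $L'$ be as in the proof of Proposition \ref{prop:energy}. Since $v$ is causal and future directed, $\operatorname{dist}(v,\R L')^2\les-\ell'(v)$. Indeed, in an orthonormal frame this reduces to $|{\bf v}-{\bf n}|^2\le2(1-{\bf v}\cdot{\bf n})$ for $|{\bf v}|\le1=|{\bf n}|$. Now $\ell(v)=dq/dt=s+\dot s$ and $\ell'-\ell=O(|s|)$. So $d^2\les C|s|-\dot s$ for a sufficiently large $C$.

In the core, $|Dh|\les\ve$ and $C|s|-\dot s\ge0$. Thus for almost every $\tau\in[\tau_0,\tau_1]$,
$$
|(D_0h)(v,v)|\les\ve+\ve\,(|s|+e^{-\tau_1})^{-2\delta}\,(C|s|-\dot s).
$$
The term containing $\dot s$ is an exact derivative, and its integral is at most $\ve\int_{-1}^1|s|^{-2\delta}ds$. The other terms are $O(\ve)$. Integrating \eqref{eq:geo}, we get $\mathsf e\le C't^{C\ve}$, where $C'$ depends on the geodesic. For $C\ve<1$ it follows that $\lambda\gtrsim\int dt/\mathsf e\to\infty$.
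\end{proof}

\end{document}
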